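\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\g}{\mathbf{g}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Stein's method and eigenfunctions of random surfaces]{Stein's method, Weil--Petersson flows, and eigenfunctions of random hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on a Weil--Petersson random hyperbolic surface of large genus, every normalized eigenfunction or approximate eigenfunction of the Laplacian, with eigenvalue in a fixed compact subset of $(1/4,\infty)$, is distributed near a typical point like $\sigma$ times Berry's Gaussian random wave, for some $\sigma\in[0,1]$. This establishes the random wave conjecture for these surfaces up to the value of $\sigma$. For approximate eigenfunctions the result is optimal, since every $\sigma$ occurs. The proof combines Stein's method with measure preserving flows on moduli space.
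\end{abstract}

\maketitle

\section{Introduction}\label{intro}

A central problem of quantum chaos is Berry's conjecture \cite{Be} that the eigenfunctions of a chaotic system look locally like a Gaussian random wave. In particular their values should be normally distributed; see \cite{HR}, \cite{Sa} for the case of hyperbolic surfaces. Ab\'ert, Bergeron and Le Masson \cite{ABL} and Ingremeau \cite{I} made the conjecture precise by viewing an eigenfunction from a random point. The paper \cite{ABL} also formulates it for surfaces of growing area with the eigenvalue kept bounded, which is the setting considered here. Gaussian limits are known for random superpositions of many eigenfunctions \cite{ABL} and for waves propagated by a noisy dynamics \cite{IV}.

Much has been learned about individual eigenfunctions of large surfaces. Le Masson and Sahlsten \cite{LS} proved quantum ergodicity (see also \cite{AS}). Their hypotheses are typical for the Weil--Petersson measure by work of Mirzakhani \cite{Mi}. Bounds for $L^p$ norms are proved in \cite{GLST} for that measure, and in \cite{KT} for random covers. These results concern the size of an eigenfunction, and we know of none that identifies the shape of its value distribution. For graphs more is known. Backhausz and Szegedy \cite{BS} proved that all approximate eigenvectors of a random regular graph are Gaussian waves, with some variance between $0$ and $1$. He, Huang and Yau \cite{HHY} obtained variance $1$ for eigenvectors at the edge of the spectrum.

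Stein's method \cite{St} was applied to eigenfunctions by Meckes \cite{Me}. Fulman \cite{F} built exchangeable pairs from the heat kernel to study traces of powers on compact Lie groups, and proposed the value distribution of approximate eigenfunctions as a further target. In both papers the pair is made by moving the point at which the function $f$ is evaluated, and the error term is small when $|\nabla f|^2$ is nearly constant. On a surface this fails even for the Gaussian wave. We move the surface instead.

Our result is as follows. Let $X$ be a Weil--Petersson random closed hyperbolic surface of genus $g$, and take $L^p$ norms with respect to area divided by total area. A function $f$ on $X$, lifted to the hyperbolic plane $\HH$ and viewed from a uniformly chosen unit tangent vector, is a random function on $\HH$ whose law we call $\nu_f$. Let $\Psi_\lambda$ be the isometry invariant centered Gaussian field on $\HH$ with variance one and $\Delta\Psi_\lambda=\lambda\Psi_\lambda$. Fix a compact interval $I\subset(1/4,\infty)$ and any sequence $\delta_g\to0$. Theorem \ref{main} states that, in probability as $g\to\infty$,
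\begin{equation}\label{result}
\sup_{\lambda\in I}\ \sup_{\substack{\|f\|_2=1\\ \|(\Delta-\lambda)f\|_2\le\delta_g}}\mathrm{dist}\big(\nu_f,\ \mathrm{law}(\sigma_f\Psi_\lambda)\big)\longrightarrow0,
\qquad \sigma_f=\sqrt{\frac{\pi}{2}}\,\|f\|_1\le1+o(1).
\end{equation}
Here $f$ is real and dist is any metric for weak convergence. No eigenfunctions are excluded, and the operator is the Laplacian itself. One consequence is that $\|f\|_\infty/\|f\|_2\to\infty$ for all these eigenfunctions.

The number $1-\sigma_f^2$ is the part of the $L^2$ mass which sits on a vanishing fraction of the surface. For approximate eigenfunctions it takes every value in $[0,1]$ (Proposition \ref{sharp}), so \eqref{result} gives the complete list of their limit laws. For exact eigenfunctions one expects $\sigma_f\to1$. We do not prove this, nor do we exclude $\sigma_f\to0$. By \eqref{result}, Berry's conjecture for random surfaces is now equivalent to uniform integrability of $f^2$, and this is an important remaining problem.

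The statement \eqref{result} is modeled on \cite{BS}, from which we also take the idea of studying an extremal eigenfunction along a Gaussian semigroup. The proof in \cite{BS} rests on entropy inequalities obtained by counting graphs, and on the finite dimensionality of the local eigenvector equation. Neither is available here. We show instead that an approximate eigenfunction which maximizes a smooth statistic, and is not negligible in $L^1$, must satisfy Stein's identity for that statistic, in the one-sided form that we need. To see this, we mark $m$ points of $X$ and switch a small deformation on or off at each of them. If the identity failed, maximizers would be so stable that those of the $2^m$ resulting surfaces would fall into few clusters. But a maximizer records a positive fraction of the switches, so many clusters are needed.

Section \ref{background} collects background. Section \ref{windows} gives estimates for narrow spectral windows, and Section \ref{pair} constructs the exchangeable pair. Section \ref{identity} proves Stein's identity for maximizers, and Section \ref{normal} deduces the Gaussian limit.

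\section{Stein's method and random surfaces}\label{background}

Let $G=PSL(2,\RR)$, identified with the unit tangent bundle of $\HH$. A closed surface $X=\Gamma\backslash\HH$ of genus $g$ has area $n=4\pi(g-1)$ and unit tangent bundle $SX=\Gamma\backslash G$. The norms $\|\cdot\|_p$ and $\|\cdot\|=\|\cdot\|_2$ and the inner product $(\cdot,\cdot)$ refer to the uniform probability measures on $X$ and $SX$, and $\av{\cdot}$ is the average over $SX$. Integrals $\int dx$ and operator kernels refer to unnormalized area. Functions are real, and $\Delta\geq0$. We write $\Pi_{\lambda,\eta}$ for the spectral projection of $\Delta$ on $[\lambda-\eta,\lambda+\eta]$.

Let $\omega_\lambda(r)$ be the radial eigenfunction on $\HH$ with eigenvalue $\lambda$ and $\omega_\lambda(0)=1$. The covariance of $\Psi_\lambda$ is $\omega_\lambda(d(z,z'))$. The measure $\nu_f$ is the law of $z\mapsto f(\theta z)$, for $\theta$ uniform in $SX$, on the space $C(\HH)$ with the topology of locally uniform convergence.

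Fix $z_1,\dots,z_d\in\HH$ and set
\[ Lf(\theta)=(f(\theta z_1),\dots,f(\theta z_d)),\qquad \Sigma_\lambda=\big(\omega_\lambda(d(z_i,z_j))\big)_{i,j}. \]
Each coordinate $L_i$ of $L$ preserves all $L^p$ norms. Let $Z_\lambda$ be a centered normal vector with covariance $\Sigma_\lambda$. In the generator form of Stein's method \cite{Ba} one uses
\[ \mathcal A_\lambda\phi(u)=\tr(\Sigma_\lambda\nabla^2\phi(u))-u\cdot\nabla\phi(u). \]
Stein's identity is $\ee\,\mathcal A_\lambda\phi(Z_\lambda)=0$, and the functions
\begin{equation}\label{OU}
\phi_{t,\lambda}(u)=\ee\,\phi\big(e^{-t}u+\sqrt{1-e^{-2t}}\,Z_\lambda\big)
\end{equation}
satisfy $\partial_t\phi_{t,\lambda}=\mathcal A_\lambda\phi_{t,\lambda}$.

We quote three known results. The first is due to Mirzakhani \cite[Section 4]{Mi}; see also \cite{Mo}.

\begin{lemma}\label{mirz}
There are $c_0>0$ and $R_g\to\infty$ such that, with Weil--Petersson probability tending to one, the first nonzero eigenvalue of $X$ is at least $c_0$, and the points of injectivity radius less than $R_g$ have total area at most $n/R_g$. Moreover $\limsup_g\pp(\mathrm{systole}(X)<\ell)\to0$ as $\ell\to0$.
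\end{lemma}

Given $\ell>0$, we call $X$ \emph{regular} if it has the first two properties and its systole is at least $\ell$. A point is \emph{thick} if its injectivity radius is at least $R_g$. Constants $C,c>0$ may depend on $I$, $\ell$ and the $z_i$, but never on $g$ or on $\lambda\in I$.

The second result is Nevo's ergodic theorem (\cite{N}, \cite{GN}), in the form used in \cite{LS}.

\begin{lemma}\label{nevo}
Suppose that the first nonzero eigenvalue of $X$ is at least $c_0$. If $E\subset G$ has finite Haar measure $|E|$ and $a\in L^2(SX)$ has mean zero, then
\[ \Big\|\int_Ea(\cdot\,\gamma)\,d\gamma\Big\|\le C|E|^{1-c}\|a\|, \]
where $C$ and $c\in(0,1)$ depend only on $c_0$.
\end{lemma}

The third is the dual Sudakov inequality \cite[Section 3.3]{LT}. Part 2 follows from part 1 by taking $[h]=\|Th\|$ and approximating $T$ by operators of finite rank.

\begin{lemma}\label{sudakov}
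\begin{enumerate}
\item Let $[\cdot]$ be a seminorm on a finite dimensional Euclidean space, and $\xi$ a standard normal vector there. A ball of radius $\rho$ can be split into at most $\exp(C\rho^2(\ee[\xi])^2/r^2)$ sets of $[\cdot]$-diameter at most $r$.
\item Let $T$ be a Hilbert--Schmidt operator. A ball of radius $\rho$ in its domain can be split into at most $\exp(C\rho^2\|T\|_{\HS}^2/r^2)$ sets whose images have diameter at most $r$.
\end{enumerate}
\end{lemma}

\section{Spectral windows}\label{windows}

Fix a smooth $\chi:\RR\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Fix $\eta_0\in(0,1)$ with $I+[-3\eta_0,3\eta_0]\subset(1/4,\infty)$. For $\lambda\in I$ and $0<\eta\le\eta_0$ put
\[ \Pi=\Pi_{\lambda,\eta},\qquad K=\chi((\Delta-\lambda)/\eta),\qquad T=(1-\Pi)(\Delta-\lambda)^{-1}. \]
On $\HH$ the operator $K$ has the radial kernel $k(r)=\int\chi((\mu-\lambda)/\eta)\,\omega_\mu(r)\varpi(\mu)\,d\mu$, where $\varpi$ is the Plancherel density, which is smooth and positive on $(1/4,\infty)$. For $r\ge1$, Harish-Chandra's expansion \cite{He} gives $\omega_\mu(r)=e^{-r/2}\,\mathrm{Re}\big(b(\mu,r)e^{ir\sqrt{\mu-1/4}}\big)$, where $b$ and its $\mu$-derivatives are bounded for $\mu$ in our range. Two integrations by parts give the first statement below, and the second is immediate:
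\begin{equation}\label{kernel}
|k(r)|\le C\eta\,e^{-r/2}(1+\eta r)^{-2},\qquad \lim_{\eta\to0}\frac{k(r)}{\eta}=c_\lambda\,\omega_\lambda(r).
\end{equation}
Here $c_\lambda=\varpi(\lambda)\int\chi>0$, and the limit is uniform for $\lambda\in I$ and bounded $r$. In particular $\int_\HH k^2\le C\eta$.

Lemma \ref{rows} transfers these bounds to $X$.

\begin{lemma}\label{rows}
Fix $\eta$. Uniformly over regular $X$, $\lambda\in I$ and thick $x$, as $g\to\infty$,
\begin{equation}\label{BS}
\int_X\big|K(x,y)-k(d(x,y))1_{d(x,y)<R_g}\big|^2dy\to0.
\end{equation}
For large $g$ and thick $x$,
\[ \Pi(x,x)\le\int K(x,y)^2dy\le C\eta,\qquad \int\big(K(\Delta-\lambda)\big)(x,y)^2dy\le C\eta^3,\qquad \int T(x,y)^2dy\le C/\eta. \]
At all other points these quantities are bounded in terms of $\eta$. In particular $\mathrm{rank}\,\Pi\le C\eta n$ for large $g$.
\end{lemma}

\begin{proof}
As the systole is at least $\ell$, the heat kernel satisfies $e^{-t\Delta}(x,x)\le C(1+1/t)$. Hence the rows of $e^{-\Delta}$ and of $(1+\Delta)^{-1}$ are bounded in $L^2(dy)$, which gives the statement about arbitrary points.

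By the Weierstrass theorem, $\chi((\mu-\lambda)/\eta)$ is within $\varepsilon e^{-\mu}$ of a finite linear combination of the functions $e^{-j\mu}$, $j\ge1$, for $\mu\geq0$. Finitely many combinations serve for all $\lambda\in I$. This changes rows by $O(\varepsilon)$ in $L^2$, both on $X$ and on $\HH$. For heat kernels the analog of \eqref{BS} follows from the method of images and Gaussian decay. This proves \eqref{BS}.

The remaining bounds follow from $\Pi\le K^2$, from $K^2(\Delta-\lambda)^2\le4\eta^2K^2$, and from
\[ T^2\le C(1+\Delta)^{-2}+C\sum_{j\geq 0:\ 2^j\eta\le\eta_0}(2^j\eta)^{-2}\,\Pi_{\lambda,2^j\eta}. \qedhere\]
\end{proof}

Lemma \ref{QE} is a version of the quantum ergodicity estimate of \cite{LS}. It is essential that it holds for all bounded observables at once, because ours will depend on an eigenfunction.

\begin{lemma}\label{QE}
Fix $\eta$, and let $X$ be regular and of large enough genus. For every $\lambda\in I$ and every measurable function $a$ from $SX$ to $d\times d$ matrices with entries in $[-1,1]$,
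\[ \big\|\Pi\big(L^*aL-\tr(\Sigma_\lambda\av{a})\big)\Pi\big\|_{\HS}^2\le C\eta^{1+c}n. \]
\end{lemma}

\begin{proof}
It suffices to treat one term $B=L_i^*aL_j$ with $a$ scalar. The operator $L_i^*L_j$ averages over circles of radius $d(z_i,z_j)$. So it multiplies an eigenfunction of eigenvalue $\mu$ by $\omega_\mu(d(z_i,z_j))$, which is $(\Sigma_\lambda)_{ij}+O(\eta)$ on the window. Thus constants contribute $O(\eta^3n)$, and we may assume that $\av a=0$ and $|a|\leq2$.

Since $\Pi\le K$,
\[ \|\Pi B\Pi\|_{\HS}^2\le\tr(BKB^*K)=\iint a(\theta)a(\theta')K(\theta z_i,\theta'z_i)K(\theta z_j,\theta'z_j)\,d\theta\,d\theta', \]
where $d\theta$ has total mass $n$. By Lemma \ref{rows} and the Cauchy--Schwarz inequality, we may replace $K$ by $k$ truncated at a large fixed radius, unfold the integral at thick points, and remove the truncation. The result is
\[ n\Big(a,\int_GH(\gamma)\,a(\cdot\,\gamma)\,d\gamma\Big)+o(n),\qquad H(\gamma)=k(d(z_i,\gamma z_i))\,k(d(z_j,\gamma z_j)), \]
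uniformly in $a$. By \eqref{kernel}, $|H|\le C\eta^2$ and $\int_G|H|\le C\eta$. Apply Lemma \ref{nevo} to the sets $\{\pm H>t\}$ and integrate in $t$. This bounds the inner product by $C\int_0^{C\eta^2}(\eta/t)^{1-c}dt\le C\eta^{1+c}$.
\end{proof}

\section{The exchangeable pair}\label{pair}

We use the Riemannian description of moduli space \cite{Tr}. Its tangent space at a hyperbolic metric $\g$ consists of the traceless, divergence free symmetric $2$-tensors, called TT tensors. These are the real parts of holomorphic quadratic differentials. The Weil--Petersson metric is a constant multiple of the $L^2$ inner product. A path in moduli space lifts to a path of hyperbolic metrics $\g_t$ on a fixed smooth surface with $\dot\g_t$ a TT tensor. The area form does not change along such a path.

For a unit vector $\theta$ on $\HH$, take the disc coordinate $z$ centered at its base point, with $\theta$ along the positive real axis, and put $q_\theta=4\,\mathrm{Re}(dz^2)$. In the orthonormal frame of geodesic polar coordinates $(r,\vartheta)$,
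\begin{equation}\label{q}
q_\theta=\cosh^{-4}(r/2)\begin{pmatrix}\cos2\vartheta&-\sin2\vartheta\\-\sin2\vartheta&-\cos2\vartheta\end{pmatrix}.
\end{equation}
This tensor and its covariant derivatives are $O(e^{-2r})$. For $\theta\in SX$, let $Q_\theta$ be the sum of $q_{\tilde\theta}$ over the lifts $\tilde\theta$ of $\theta$. This is the classical Schiffer variation. By unfolding and the mean value property, $\int_XQ_\theta\cdot e\,dx$ is a universal positive multiple of $e(\theta,\theta)$ for each TT tensor $e$. Thus for an orthonormal basis $(e_j)$ of TT tensors in $L^2(dx)$,
\begin{equation}\label{bergman}
Q_\theta=c\sum_je_j(\theta,\theta)\,e_j.
\end{equation}

Let $\mathcal Y$ be the manifold of all $Y=(X,\theta_1,\dots,\theta_m)$ with $\theta_i\in SX$, up to orientation preserving isometry. Give it the probability measure under which $X$ has the Weil--Petersson law and the $\theta_i$ are independent and uniform. Let $x_i$ be the base point of $\theta_i$. A TT tensor $e$ has a \emph{horizontal lift} to $\mathcal Y$, given by
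\[ \dot\g=e,\qquad\dot x_i=0,\qquad\dot\theta_i=-\tfrac12\g^{-1}e\,\theta_i. \]
The last equation transports tangent planes isometrically. So it commutes with rotations and preserves the uniform measure on $SX$. Let $V_i^0$ be the horizontal lift of $Q_{\theta_i}$.

\begin{lemma}\label{div}
Where the systole is at least $\ell/2$, one has $|\dv V_i^0|\le C$.
\end{lemma}

\begin{proof}
For fields $e,e'$ of TT tensors, put $D_ee'=\partial_ee'-\frac12(e\g^{-1}e'+e'\g^{-1}e)$. This is the derivative of $e'$ relative to the isometric transport, so it is traceless. It is compatible with the $L^2$ inner product, and $D_ee'-D_{e'}e$ is the Lie bracket. Hence the TT part of $D_ee'$ is the Levi-Civita derivative for the Weil--Petersson metric.

Choose a local orthonormal frame $(e_j)$ whose Levi-Civita derivatives vanish at the given surface. Horizontal transport preserves the measure on the fibers of $\mathcal Y$, so the lifts of the $e_j$ have zero divergence there. By \eqref{bergman},
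\[ \dv V_i^0=c\,S(\theta_i,\theta_i),\qquad S=\sum_jD_{e_j}e_j. \]
The tensor $S$ is traceless and orthogonal to the TT tensors. Differentiating the equations $\dv_\g e_j=0$ shows that $|\dv S|\le C\sum_j|e_j||\nabla e_j|$ pointwise. By Cauchy's estimates on an embedded disc, evaluation of a TT tensor or of its derivative at a point is a bounded functional on $L^2(dx)$. So $\sum_j(|e_j|^2+|\nabla e_j|^2)\le C$, and $|\dv S|\le C$.

Being orthogonal to the TT tensors, $S$ is the traceless part of the Lie derivative of $\g$ along a vector field $W$. In curvature $-1$ this gives $\dv S=-(\nabla^*\nabla+1)W$. The maximum principle for $|W|^2$ shows that $|W|\le C$. Interior elliptic estimates on $\HH$ then give $|\nabla W|\le C$, and so $|S|\le C$.
\end{proof}

Fix a smooth $b_0:[0,\infty)\to[0,1]$ vanishing on $[0,1]$ and equal to $1$ on $[2,\infty)$. Choose a lift $\tilde x_i\in\HH$ of $x_i$, and put $\beta_i=\prod_yb_0(d(\tilde x_i,y))$, where $y$ runs over all the other lifts of $x_1,\dots,x_m$. This is a smooth function on $\mathcal Y$ which does not depend on the directions of the vectors.

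Rotating $\theta_i$ by a right angle preserves the measure and changes the sign of $\beta_iV_i^0$. So $\dv(\beta_iV_i^0)$ has mean zero as a function of the angle $\vartheta_i$ of $\theta_i$. Let $U_i$ be its primitive in $\vartheta_i$ with mean zero. Then
\[ V_i=\beta_iV_i^0-U_i\,\partial/\partial\vartheta_i \]
has zero divergence. For $\epsilon\in\{0,1\}^m$ let $\Phi^t_\epsilon$ be the flow of $\sum_i\epsilon_iV_i$.

\begin{lemma}\label{flow}
The flows $\Phi_\epsilon^t$ are complete and measure preserving. If $Y$ is random, $\epsilon$ is uniform and independent of $Y$, and $Y'=\Phi_\epsilon^\tau(Y)$, then $Y'$ has the law of $Y$ and is independent of $\epsilon$.
\end{lemma}

\begin{proof}
Along the flow $\dot\g_t=\sum_i\epsilon_i\beta_iQ_{\theta_i}$. The lifts $y$ of the points with $\beta_i\ne0$ are $1$-separated. Summing over them,
\begin{equation}\label{speed}
|\nabla^j\dot\g_t|\le C_j\sum_ye^{-2d_t(\cdot,y)}\le C_j',
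\end{equation}
with absolute constants. So $\g_t$ is $e^{C|t|}$-bi-Lipschitz to $\g_0$. By Mumford's compactness criterion the trajectory stays in a compact set for bounded times. A complete flow of zero divergence preserves the measure. The last statement follows by conditioning on $\epsilon$.
\end{proof}

Rotating all the $\theta_i$ by a right angle reverses the flow, so the surfaces $X,X'$ underlying $Y,Y'$ form an exchangeable pair. Primes will denote objects attached to $Y'$. The path $\g_t$ identifies $L^2(X)$ with $L^2(X')$, and the isometric transport identifies $SX$ with $SX'$.

Define a function on $X$ by
\[ w(x)=\min\Big(1,\ \sum_ye^{-3d(\tilde x,y)/2}\Big), \]
where $y$ runs over all lifts of $x_1,\dots,x_m$. Then $\int w\,dx\le Cm$, and $\ee[w(x)\,|\,X]\le Cm/n$. For the rest of this section let $v\in\ran\Pi_{\lambda,\delta}$ on $X$, with $\lambda\in I$, $\delta\le1$ and $\|v\|\le1$. Put
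\[ s=(\Delta'-\Delta)v,\qquad A_R(x)=\sup_{B(x,R)}\big(|\nabla v|+|\nabla^2v|\big). \]
Elliptic estimates on $\HH$, averaged over the center, give $\|A_R\|\le C_R$ on every surface.

\begin{lemma}\label{compare}
There are $R_0$ and $\tau_0>0$ such that for $\tau\le\tau_0$, on every surface and at every point,
\[ |s|\le C\tau\min(w,w')A_{R_0},\qquad|L'v-Lv|\le CwA_{R_0}. \]
\end{lemma}

\begin{proof}
For small $\tau$ and $0\le t\le\tau$ one has $2d_t\ge\frac32\max(d,d')$. By \eqref{speed}, the two metrics and their Christoffel symbols differ by $O(\tau\min(w,w'))$. This gives the first bound. The function $w$ varies by a bounded factor on balls of bounded radius. So by Gronwall's inequality, corresponding geodesics of bounded length starting at $x$ stay within $Cw(x)$ of each other. This gives the second bound.
\end{proof}

Next we show that $s$ records which switches are on. For $\theta\in SX$ with lift $\tilde\theta$ based at $\tilde x$, define
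\[ a_R(\theta)=\int_{B(\tilde x,R)}\omega_\lambda(d(\tilde x,y))\;q_{\tilde\theta}\cdot\nabla^2v\;dy. \]
Call an index $i$ \emph{isolated} if $\sum_ye^{-3d(\tilde x_i,y)/2}\le\tau$ on $X$, the sum being over all lifts of $x_1,\dots,x_m$ other than $\tilde x_i$.

\begin{lemma}\label{local}
Let $X$ be regular, $R\geq1$, and $\tau$ small in terms of $R$ and $\ell$. If $i$ is isolated, then $|s|\le C_R\tau A_{2R}(x_i)$ on $B'(x_i,R)$, and
\[ \int_{B'(x_i,R)}\omega_\lambda(d'(x_i,x))\,s(x)\,dx=\tau\epsilon_i\,a_R(\theta_i)+O_R(\tau^2)A_{2R}(x_i). \]
\end{lemma}

\begin{proof}
The other lifts are at distance at least $\frac23\log(1/\tau)$ from $\tilde x_i$. So $B(x_i,2R)$ is embedded and $\beta_i=1$ near the whole trajectory. By Lemma \ref{div}, $|U_i|\le C$ along it, and so $\theta_i$ moves by $O(\tau)$. By \eqref{speed}, $\g_t-\g_0=O(\tau)$ in each $C^j$ norm. Hence on $B(x_i,2R)$ the tensor $q_{\theta_i}$ changes by $O_R(\tau)$ in $C^1$ during the flow. The other lifts contribute $O_R(\tau)$ to $\dot\g_t$ there. Therefore $\g'=\g+\tau\epsilon_iq_{\theta_i}+O_R(\tau^2)$ in $C^1$ on this ball. Since $q_{\theta_i}$ is traceless and divergence free,
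\[ s=\tau\epsilon_i\,q_{\theta_i}\cdot\nabla^2v+O_R(\tau^2)A_{2R}(x_i). \]
Replacing $d'$ by $d$, in the integrand and in the ball, makes an error of the same order.
\end{proof}

\begin{lemma}\label{signal}
For each $\kappa>0$ there is $c_1>0$ with the following property. If $R$ is large enough, $\delta$ is small in terms of $R$ and $\kappa$, and $\|v\|_1\ge\kappa$, then $|a_R|\ge c_1$ on a fraction at least $c_1$ of $SX$.
\end{lemma}

\begin{proof}
Let $\nabla_0^2$ be the traceless Hessian. Expand an eigenfunction on $\HH$ of eigenvalue $\mu$ in a Fourier series in $\vartheta$. By \eqref{q}, the integral defining $a_R(\theta)$ depends only on the $\cos2\vartheta$ term. That term is determined by the value of $\nabla_0^2$ on $(\theta,\theta)$. So the integral is this value times a continuous function $b_R(\lambda,\mu)$, and
\[ a_R(\theta)=\big(\nabla_0^2\,b_R(\lambda,\Delta)v\big)(\theta,\theta). \]

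To compute $b_R(\lambda,\lambda)$, write $\omega_\lambda(r)=P(\cosh r)$ with $P$ a Legendre function, and put
\[ \psi(r)=\omega_\lambda''(r)-\coth r\;\omega_\lambda'(r)=\sinh^2r\;P''(\cosh r). \]
This is the associated Legendre function of order two, so $u=\psi(r)\cos2\vartheta$ has eigenvalue $\lambda$. Also $\nabla_0^2u(\theta,\theta)=2P''(1)=\lambda(\lambda+2)/4$. Integrate by parts twice, using $\dv q_\theta=0$. The functions $u,\omega_\lambda$ and their gradients are bounded, so the boundary terms are $O(e^{-R})$. By \eqref{q}, $q_\theta\cdot\nabla^2\omega_\lambda=\cosh^{-4}(r/2)\,u$. Thus
\[ \frac{\lambda(\lambda+2)}4\,b_R(\lambda,\lambda)=\pi\int_0^R\psi(r)^2\cosh^{-4}(r/2)\sinh r\,dr+O(e^{-R}). \]
So $c\le b_R(\lambda,\lambda)\le C$ for all large $R$.

In curvature $-1$ one has $\dv\dv\nabla_0^2=\frac12\Delta(\Delta+2)$. In particular $\nabla_0^2$ is bounded in $L^2$ on our spectral range. Choose a smooth compactly supported radial kernel whose Selberg transform is positive on $I$. Convolution with this kernel, composed with $\dv\dv$, is bounded on $L^1$. It takes $\nabla_0^2v$ to a multiple of $v$, bounded below, plus an error $O(\delta)$ in $L^2$. Hence $\|v\|_1\le C\|\nabla_0^2v\|_1+C\delta$.

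For small $\delta$ we conclude that $\|a_R\|_1\ge c\kappa$ and $\|a_R\|\le C$, with $c,C$ independent of $R$. The Paley--Zygmund inequality completes the proof.
\end{proof}

\section{Stein's identity for maximizers}\label{identity}

Let $\phi_\lambda:\RR^d\to\RR$, $\lambda\in I$, be a family which is bounded in the $C^3$ norm and Lipschitz in $\lambda$ for the $C^2$ norm. Define
\[ F_X(\lambda,v)=\av{\phi_\lambda(Lv)},\qquad D_X(\lambda,v)=-\av{(\mathcal A_\lambda\phi_\lambda)(Lv)}, \]
\[ M(X,\delta)=\max\{F_X(\lambda,v):\ \lambda\in I,\ v\in\ran\Pi_{\lambda,\delta},\ \|v\|\le1\}. \]
For $\|v\|\le1$, both $F_X$ and $D_X$ are Lipschitz functions of $\lambda$ and of $Lv\in L^2$. In this section $g$ runs through an infinite set of genera, and $\delta_g\to0$ slowly enough that
\begin{equation}\label{slow}
\lim_{t\to0}\ \limsup_g\ \ee\big[M(X,t)-M(X,\delta_g)\big]=0.
\end{equation}

Fix $\kappa>0$. Call $X$ \emph{bad} if some pair $(\lambda,v)$ attaining $M(X,\delta_g)$ has
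\[ D_X(\lambda,v)\ge\kappa\qquad\text{and}\qquad\|v\|_1\ge\kappa. \]
The goal of this section is to show that bad surfaces are rare. For each $X$ select a maximizing pair $(\lambda,v)$ measurably, with these two properties if $X$ is bad.

Fix $\alpha>0$, and choose $\ell$ so that $X$ is regular with probability at least $1-\alpha$ for large $g$. Let $c_1$ be given by Lemma \ref{signal}. From now on constants may also depend on $\kappa$, $\alpha$ and the family $\phi_\lambda$. We use five more parameters, chosen in this order:
\[ R\text{ large},\qquad N\text{ large},\qquad\tau\text{ small},\qquad p\text{ small},\qquad\delta_0\text{ small}. \]
Finally $g$ is large. Constants do not depend on these parameters unless a subscript says so. Put
\[ m=\lfloor pn\rfloor,\qquad\rho=\tau^{3/2},\qquad\eta_1=Np, \]
and take $(Y,\epsilon,Y')$ as in Lemma \ref{flow}. Let $J'$ be the set of $i$ for which $x_i$ is thick in $X'$.

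Lemma \ref{typical} lists the properties of the pair that we use.

\begin{lemma}\label{typical}
There are constants $C$ and $C_R$ such that the following hold outside an event of probability $10\alpha$.
\begin{enumerate}
\item $X$ and $X'$ are regular, $\|L'v-Lv\|\le C\sqrt p$, and $s=\sqrt{w'}\,b$ with $\|b\|\le C\tau\sqrt p$.
\item $M(X',p^{1/4})\le M(X,\delta_g)+\rho^3$.
\item The set $J$ of isolated $i\in J'$ with $A_{2R}(x_i)\le C_R$ omits at most $c_1m/100$ indices.
\item If $X$ is bad, then at least $c_1m/3$ indices have $\epsilon_i=1$ and $|a_R(\theta_i)|\ge c_1$.
\item Writing $r=d'(x_i,x)$,
\[ \frac1m\sum_{i\in J'}\int_{R<r<R_g}e^{-r}(1+\eta_1r)^{-4}\,w'(x)\,dx\le C(e^{-R}+1/N). \]
\end{enumerate}
\end{lemma}

\begin{proof}
The function $v$ depends only on $X$, so $\ee\|\sqrt wA_{R_0}\|^2\le Cp$. Part 1 follows from Lemma \ref{compare}, the bound $\min(w,w')\le\sqrt{ww'}$, and Markov's inequality.

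For part 2, note that $v$ is within $p^{-1/4}(\delta_g+\|s\|)$ of $\Pi'_{\lambda,p^{1/4}}v$. Hence
\[ M(X',p^{1/4})-M(X,\delta_g)+Z\ge0,\qquad Z=Cp^{-1/4}(\delta_g+\|s\|)+C\|L'v-Lv\|, \]
and $\ee Z\le Cp^{1/4}+o(1)$. Since $X'$ has the law of $X$, \eqref{slow} shows that this nonnegative variable has mean less than $\alpha\rho^3$ when $p$ is small and $g$ is large. Apply Markov's inequality.

On a regular surface, the other lifts of a thick point $x_i$ itself contribute $o(1)$ to the sum defining isolation. The remaining points contribute $O(p)$ in expectation. So when $X$ and $X'$ are regular, the expected fraction of indices outside $J$ is at most $Cp/\tau+\|A_{2R}\|^2/C_R^2+o(1)$. This gives part 3. Part 4 follows from Lemma \ref{signal} and the law of large numbers.

For part 5 use that the $x_i$ are independent and uniform on $X'$. Fix a thick $x_i$, and bound $w'$ by the sum in its definition. The lift $\tilde x_i$ contributes $O(e^{-R})$ to the integral, and the other lifts of $x_i$ contribute $o(1)$. The other points contribute at most $Cp\int_0^\infty(1+\eta_1r)^{-4}dr\le C/N$ in expectation. Markov's inequality finishes the proof.
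\end{proof}

We now reverse the point of view. Fix $Y'$ and $\lambda_0\in I$. Each $\epsilon$ determines $Y=\Phi_\epsilon^{-\tau}(Y')$, and so a pair $(\lambda_\epsilon,v_\epsilon)$ with $v_\epsilon\in L^2(X')$. Let $\mathcal E$ be the set of $\epsilon$ such that $X$ is bad, parts 1 to 5 of Lemma \ref{typical} hold, and $|\lambda_\epsilon-\lambda_0|\le\delta_0$. We shall bound the size of $\mathcal E$.

Until this is done, the operators $L,\Pi,K,T$ and the functionals $F,D$ are those of $X'$ and $\lambda_0$, and we write $\phi=\phi_{\lambda_0}$ and $M'=M(X',p^{1/4})$. For $\epsilon\in\mathcal E$, parts 1 and 2 of Lemma \ref{typical} give
\begin{equation}\label{source}
(\Delta'-\lambda_0)v_\epsilon=\sqrt{w'}\,b_\epsilon+e_\epsilon,\qquad\|b_\epsilon\|\le C\tau\sqrt p,\qquad\|e_\epsilon\|\le2\delta_0,
\end{equation}
\begin{equation}\label{nearmax}
F(v_\epsilon)\ge M'-2\rho^3,\qquad D(v_\epsilon)\ge\kappa/2.
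\end{equation}

Lemma \ref{clusters} is the step which uses the failure of Stein's identity.

\begin{lemma}\label{clusters}
The set $\mathcal E$ can be split into at most $\exp(C\tau^{1/4}m)$ classes, in each of which the functions $v_\epsilon$ form a set of diameter at most $\rho$.
\end{lemma}

\begin{proof}
Let $c'$ and $r_0$ be small constants. For $r\in[\rho,r_0]$ take the window $\eta=p\tau r^{-3/2}$, and put $E_r=\tau r^{-1/2}m$. By Lemma \ref{rows} and the bounds $w'\le1$, $\int w'\le Cm$, we have $\|T\sqrt{w'}\|_{\HS}^2\le Cm/\eta$. By \eqref{source},
\[ (1-\Pi)v_\epsilon=T\sqrt{w'}\,b_\epsilon+O(\delta_0/\eta). \]
Since $\tau^2pm/(\eta r^2)=E_r$, part 2 of Lemma \ref{sudakov} splits $\mathcal E$ into $\exp(CE_r)$ classes within which
\begin{equation}\label{tail}
\|(1-\Pi)(v_\epsilon-v_{\epsilon'})\|\le c'r.
\end{equation}
For $r=r_0$, apply the same lemma to $\Pi$, whose rank is at most $C\eta n\le C\tau m$. This splits $\mathcal E$ into $\exp(C\tau m)$ classes of diameter at most $r_0$.

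We claim that a class of diameter at most $r$ can be split into $\exp(CE_r)$ classes of diameter at most $r/2$. The lemma follows from the claim, because the sum of $E_r$ over $r=2^{-j}r_0\ge\rho$ is at most $C\tau\rho^{-1/2}m=C\tau^{1/4}m$.

To prove the claim we may assume \eqref{tail}. Fix a member $v_*$ of the class, and put
\[ \bar a=\av{\tr(\Sigma_{\lambda_0}\nabla^2\phi(Lv_*))},\qquad \mu=\av{\nabla\phi(Lv_*)\cdot Lv_*},\qquad B=L^*\,\nabla^2\phi(Lv_*)\,L-\bar a. \]
Then $\mu-\bar a=D(v_*)\ge\kappa/2$. Suppose that two members $\bar v+h$ and $\bar v-h$ of the class are more than $r/2$ apart, so that $r/4<\|h\|\le r/2$. Since $\|\bar v\|^2\le1-\|h\|^2$, the function $u=(1+\|h\|^2/2)\bar v$ has norm at most one. By \eqref{source}, $\|(\Delta'-\lambda_0)u\|\le C\sqrt p$. So $u$ is within $Cp^{1/4}$ of its projection on the window of width $p^{1/4}$, and $F(u)\le M'+Cp^{1/4}$. By \eqref{nearmax}, for small $p$,
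\begin{equation}\label{mid}
F(\bar v+h)+F(\bar v-h)-2F(u)\ge-5\rho^3.
\end{equation}

Put $U=\min(1,|L(\bar v-v_*)|+|Lh|)$, so that $\|U\|\le Cr$. Taylor's formula gives
\begin{align*}
F(\bar v+h)+F(\bar v-h)-2F(\bar v)&\le\bar a\|h\|^2+(h,Bh)+C\av{U|Lh|^2},\\
2F(u)-2F(\bar v)&\ge(\mu-Cr)\|h\|^2.
\end{align*}
Define a seminorm by
\[ [h]=\|\Pi B\Pi h\|+r^{1/2}\|\Pi h\|_4. \]
By \eqref{tail} and the Cauchy--Schwarz inequality,
\[ (h,Bh)\le r[h]+Cc'r^2,\qquad\av{U|Lh|^2}\le C\|U\|\,\|\Pi h\|_4^2+C(c'r)^2\le C[h]^2+Cc'r^2. \]
Inserting these bounds in \eqref{mid}, and using $\rho\le r$, we obtain
\[ \kappa r^2/32\le r[h]+C[h]^2+C(c'+r)r^2. \]
The constant in this inequality does not depend on $c'$ or $r_0$. If these are small, it follows that $[h]\ge cr$.

It is therefore enough to split the class into sets of $[\cdot]$-diameter at most $cr$. Let $\xi$ be a standard normal vector in $\ran\Pi$. The variance of $\xi(x)$ is $n\Pi(x,x)$, so Lemma \ref{rows} gives $\ee\|\xi\|_4^4\le C(\eta n)^2$. Lemma \ref{QE} gives $\ee\|\Pi B\Pi\xi\|^2\le C\eta^{1+c}n$. For small $p$ we have $\eta^c\le\rho\le r$, and hence $(\ee[\xi])^2\le Cr\eta n\le CE_r$. The vectors $\Pi v_\epsilon$ lie in a ball of radius $r$, so part 1 of Lemma \ref{sudakov} proves the claim.
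\end{proof}

Now use the window $\eta_1$, with its operator $K$ and kernel $k$. For $\epsilon\in\mathcal E$ put $s_\epsilon=\sqrt{w'}\,b_\epsilon$, and define $y(\epsilon)\in\RR^{J'}$ by
\[ y_i(\epsilon)=\frac1{\tau\eta_1}\int_{B'(x_i,R)}k(d'(x_i,x))\,s_\epsilon(x)\,dx. \]
Give $\RR^{J'}$ the norm $(m^{-1}\sum_iy_i^2)^{1/2}$. Lemma \ref{read} shows that the class of $\epsilon$ nearly determines $y(\epsilon)$.

\begin{lemma}\label{read}
Let $\zeta>0$. Each class of Lemma \ref{clusters} can be split into at most
\[ \exp\big(C\zeta^{-2}(e^{-R}+1/N+N\tau)\,m\big) \]
subclasses, in each of which the vectors $y(\epsilon)$ form a set of diameter at most $\zeta$.
\end{lemma}

\begin{proof}
By \eqref{source},
\[ \tau\eta_1y_i(\epsilon)=\big(K(\Delta'-\lambda_0)v_\epsilon\big)(x_i)-(Ke_\epsilon)(x_i)-\int k_i(x)\,b_\epsilon(x)\,dx, \]
where $k_i(x)=\big(K(x_i,x)-k(d'(x_i,x))1_{d'(x_i,x)\le R}\big)\sqrt{w'(x)}$. With our normalizations, an operator from $L^2(X')$ to $\RR^{J'}$ with rows $f_i$ has squared Hilbert--Schmidt norm $(n/m)\sum_i\int f_i^2\,dx$. By Lemma \ref{rows}, \eqref{kernel} and part 5 of Lemma \ref{typical}, the squared norms of the three operators above are at most
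\[ Cn\eta_1^3,\qquad Cn\eta_1,\qquad Cn\eta_1^2(e^{-R}+1/N). \]
Their arguments lie in balls of radii $\rho$, $2\delta_0$ and $C\tau\sqrt p$ respectively. Apply part 2 of Lemma \ref{sudakov} to each, with diameter $\zeta\tau\eta_1/3$. The logarithms of the numbers of pieces are at most $C\zeta^{-2}$ times
\[ \frac{\rho^2\eta_1n}{\tau^2}\le2N\tau m,\qquad\frac{\delta_0^2n}{\tau^2\eta_1},\qquad(e^{-R}+1/N)\,m. \]
The second is at most $N\tau m$ when $\delta_0$ is small.
\end{proof}

We can now prove the main result of this section.

\begin{theorem}\label{stein}
Assume \eqref{slow}, and let $\kappa>0$. With probability tending to one, every pair $(\lambda,v)$ attaining $M(X,\delta_g)$ satisfies $D_X(\lambda,v)<\kappa$ or $\|v\|_1<\kappa$.
\end{theorem}

\begin{proof}
Put $c_2=\frac12c_1\min_Ic_\lambda$ and $\zeta^2=c_1c_2^2/100$. Choose $R$ and $N$, and then $\tau$, so that Lemmas \ref{clusters} and \ref{read} split $\mathcal E$ into at most $e^{c_1m/64}$ subclasses in all.

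Let $\epsilon\in\mathcal E$, and let $J(\epsilon)$ be the set in part 3 of Lemma \ref{typical}. By Lemma \ref{local} and \eqref{kernel}, for $i\in J(\epsilon)$,
\[ \big|y_i(\epsilon)-c_{\lambda_0}\epsilon_i\,a_R(\theta_i)\big|\le c_2/2, \]
provided that $\tau$, $p$ and $\delta_0$ are small. Thus $|y_i(\epsilon)|\le c_2/2$ if $i\in J(\epsilon)$ and $\epsilon_i=0$. By parts 3 and 4 of Lemma \ref{typical}, $|y_i(\epsilon)|\ge c_2$ for at least $c_1m/4$ indices.

Fix a subclass and a member $\epsilon^0$ of it, and let $S=\{i:|y_i(\epsilon^0)|\ge c_2\}$. Suppose that $\epsilon$ is in the subclass, $i\in S$, and $\epsilon_i=0$. Then $i\notin J(\epsilon)$ or $|y_i(\epsilon)-y_i(\epsilon^0)|\ge c_2/2$. So the number of zeros of $\epsilon$ on $S$ is at most
\[ \frac{c_1m}{100}+\frac{4\zeta^2m}{c_2^2}=\frac{c_1m}{20}\le\frac{|S|}4. \]
By Hoeffding's inequality the subclass has at most $2^me^{-|S|/8}\le2^me^{-c_1m/32}$ members. Hence $|\mathcal E|\le2^me^{-c_1m/64}$, for every $Y'$ and $\lambda_0$.

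By Lemma \ref{flow}, $\epsilon$ is uniform given $Y'$. Letting $\lambda_0$ run through a $\delta_0$-net of $I$, we obtain
\[ \pp(X\text{ is bad})\le10\alpha+C\delta_0^{-1}e^{-c_1m/64}. \]
Since $m\to\infty$ with $g$ and $\alpha$ was arbitrary, the theorem follows.
\end{proof}

\section{The Gaussian limit}\label{normal}

First we integrate Theorem \ref{stein} along the semigroup \eqref{OU}.

\begin{lemma}\label{hull}
Let $\phi\in C_c^\infty(\RR^d)$, $\varepsilon>0$ and $\delta_g\to0$, and put $\Theta(\lambda)=\max_{0\le\sigma\le1}\ee\,\phi(\sigma Z_\lambda)$. With probability tending to one,
\[ \av{\phi(Lv)}\le\Theta(\lambda)+\varepsilon \]
for all $\lambda\in I$ and all $v\in\ran\Pi_{\lambda,\delta_g}$ with $\|v\|\le1$.
\end{lemma}

\begin{proof}
For each $t$, the family $\phi_{t,\lambda}-\Theta(\lambda)$ satisfies the hypotheses of Section \ref{identity}. Indeed, Gaussian interpolation gives $|\ee\psi(Z_\lambda)-\ee\psi(Z_{\lambda'})|\le C\|\psi\|_{C^2}|\lambda-\lambda'|$. Call the associated quantities $F_t$, $D_t$, $M_t$. For $\|v\|\le1$ one has $\partial_tF_t=-D_t$. One also has $|\partial_t^2F_t|\le C$, because $|\mathcal A_\lambda^2\phi_{t,\lambda}(u)|\le C(1+|u|^2)$.

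Fix $t_*$ large and then $\kappa$ small, with $t_*/\kappa$ an integer, and consider the times $t_j=j\kappa\le t_*$. It suffices to show that every sequence of genera has a subsequence along which the lemma holds. Choose a subsequence along which $\ee M_{t_j}(X,1/l)$ converges for all $j$ and all integers $l\ge1$. The limits are bounded and nonincreasing in $l$. Increasing $\delta_g$ only strengthens the lemma, so we may assume that $\delta_g\to0$ slowly enough for \eqref{slow} to hold for every $t_j$.

Write $M_j=M_{t_j}(X,\delta_g)$. With probability tending to one, the conclusion of Theorem \ref{stein} holds for every $j$. Let $(\lambda,v)$ attain $M_j$, where $t_j<t_*$. If $D_{t_j}(\lambda,v)<\kappa$, then
\[ M_j\le F_{t_{j+1}}(\lambda,v)+C\kappa^2\le M_{j+1}+C\kappa^2. \]
If $\|v\|_1<\kappa$, then $M_j\le C\kappa$, since $\phi_{t,\lambda}(0)\le\Theta(\lambda)$ by \eqref{OU}. For the same reason $M_{t_*}(X,\delta_g)\le Ce^{-t_*}$. Altogether,
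\[ M_0\le C(\kappa t_*+\kappa+e^{-t_*})\le\varepsilon. \qedhere\]
\end{proof}

This leads to the main theorem of the paper.

\begin{theorem}\label{main}
Let $I\subset(1/4,\infty)$ be a compact interval, $\delta_g\to0$ and $\varepsilon>0$. Let $X$ be a Weil--Petersson random closed hyperbolic surface of genus $g$. With probability tending to one as $g\to\infty$, the following holds. For every $\lambda\in I$ and every real $f$ with $\|f\|=1$ and $\|(\Delta-\lambda)f\|\le\delta_g$, the number $\sigma_f=\sqrt{\pi/2}\,\|f\|_1$ is at most $1+\varepsilon$, and
\[ \mathrm{dist}\big(\nu_f,\ \mathrm{law}(\sigma_f\Psi_\lambda)\big)\le\varepsilon. \]
\end{theorem}

\begin{proof}
Such an $f$ is within $\sqrt{\delta_g}$ of $\Pi_{\lambda,\sqrt{\delta_g}}f$, so Lemma \ref{hull} applies to it. Suppose that the theorem fails. Take all tuples $(z_i)$ from a countable dense subset of $\HH$, and for each $d$ a countable uniformly dense subset of $C_c^\infty(\RR^d)$. By a diagonal argument there are surfaces $X_g$, along a sequence of genera, with first nonzero eigenvalue at least $c_0$, and pairs $(\lambda_g,f_g)$ which violate the conclusion but satisfy $\av{\phi(Lf_g)}\le\Theta(\lambda_g)+o(1)$ for each of these tuples and functions.

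By elliptic estimates, the $H^2$ norm of $z\mapsto f_g(\theta z)$ on any fixed ball has bounded mean square. So the laws $\nu_{f_g}$ are tight. Pass to a subsequence with $\lambda_g\to\lambda$ and $\nu_{f_g}\to\nu$. By density and tightness,
\[ \int\phi\,d\nu\le\max_{0\le\sigma\le1}\ee\,\phi(\sigma\Psi_\lambda) \]
for every bounded continuous $\phi$ on $C(\HH)$ which depends on finitely many values. These functions form a vector space which separates measures. The mixtures of the laws of $\sigma\Psi_\lambda$, $0\le\sigma\le1$, form a compact convex set. By the Hahn--Banach theorem, $\nu$ is such a mixture.

The measure $\nu$ is $G$-invariant. Apply Lemma \ref{nevo}, with $E$ compact, to centered bounded continuous functionals of $z\mapsto f_g(\theta z)$, and pass to the limit. By density the same inequality holds for all functions of mean zero in $L^2(\nu)$. Taking $|E|$ large shows that $\nu$ is ergodic, and so is an extreme point of the set of invariant laws. Each $\sigma\Psi_\lambda$ has an invariant law, so $\nu=\mathrm{law}(\sigma\Psi_\lambda)$ for a single $\sigma\in[0,1]$.

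Finally, the functions $|f_g|$ are uniformly integrable, so $\|f_g\|_1\to\sigma\sqrt{2/\pi}$ and $\sigma_{f_g}\to\sigma$. This is a contradiction.
\end{proof}

The following consequence does not involve $\sigma_f$. Here $Z$ is a standard normal variable.

\begin{cor}
Fix $p\geq1$ and $\varepsilon>0$. With probability tending to one, every $f$ as in Theorem \ref{main}, and in particular every normalized eigenfunction with eigenvalue in $I$, satisfies $\|f\|_\infty\ge1/\varepsilon$ and
\[ \|f\|_p^p\le\ee|Z|^p+\varepsilon\quad\text{if }p<2,\qquad\|f\|_p^p\ge\ee|Z|^p-\varepsilon\quad\text{if }p>2. \]
\end{cor}

\begin{proof}
Consider a sequence of normalized functions whose values converge in law to $\sigma Z$, with $\sigma\le1$. For $p<2$ the moments converge to $\sigma^p\,\ee|Z|^p$. Let $p>2$. If $\sigma=1$, use Fatou's lemma. If $\sigma<1$, then $f^2$ is not uniformly integrable along any subsequence, and so $\|f\|_p\to\infty$. The bound for $\|f\|_\infty$ follows by taking $p$ large.
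\end{proof}

To conclude, we show that the list of limits in Theorem \ref{main} cannot be shortened.

\begin{prop}\label{sharp}
Let $\lambda>1/4$ and $\sigma\in[0,1]$. There is a sequence $\delta_g\to0$ such that, with probability tending to one, some $f$ with $\|f\|=1$ and $\|(\Delta-\lambda)f\|\le\delta_g$ has $|\sigma_f-\sigma|\le\delta_g$.
\end{prop}

\begin{proof}
Fix $\eta$ and $\ell$, and let $X$ be regular. For thick $x$, \eqref{BS} shows that all but an arbitrarily small part of the $L^2$ mass of $K(x,\cdot)$ lies in a ball of bounded radius. So the ratio $\|\cdot\|_1/\|\cdot\|$ tends to $0$ for this function.

Let $\xi$ be a standard normal vector in $\ran\Pi_{\lambda,2\eta}$. By Lemma \ref{rows}, the variance of $K\xi(x)$ is $n(\int_\HH k^2+o(1))$ at thick points and $O(n)$ elsewhere. Hence $\ee\|K\xi\|_1\ge(\sqrt{2/\pi}-o(1))\,\ee\|K\xi\|$, and for some realization the ratio is at least $\sqrt{2/\pi}-o(1)$.

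The unit sphere of $\ran\Pi_{\lambda,2\eta}$ is connected, so it contains an $f$ with $\sigma_f=\sigma+o(1)$. Now let $\eta$ and $\ell$ tend to zero slowly.
\end{proof}

\end{document}
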